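\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dint}{\mathrm{d}}
\newcommand{\Cone}{\mathcal{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Smoothing Lipschitz Riemannian metrics with lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Lipschitz Riemannian metric on a closed manifold with curvature at least $\kappa$ in the sense of Alexandrov is a uniform limit of smooth metrics with sectional curvature at least $\kappa-o(1)$. We also prove the corresponding result for distributional lower Ricci bounds. Two ingredients are combined: (1) the Friedrichs-type estimates of Calisti, Graf, Hafemann, Kunzinger and Steinbauer, by which regularisation violates a curvature bound only by an error that is bounded and small in $L^p$, and (2) a mechanism that removes such an error. For sectional curvature this is a new estimate showing that the Ricci flow almost preserves lower bounds when its curvature is $O(t^{-1/2})$. For Ricci curvature it is a conformal change built from the Monge--Amp\`ere equation.
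\end{abstract}
\emph{MSC2020: }53C20; 53C21, 53C23, 53E20\\
\emph{Keywords: }Alexandrov spaces, smoothing, low regularity, distributional curvature, Ricci flow

\tableofcontents

\section{Introduction}

Lower bounds on sectional and Ricci curvature make sense far beyond smooth Riemannian geometry, and they persist under limits. Ever since the foundational work on Alexandrov spaces \cite{BGP92} it has been a basic problem to understand the converse: when is a singular space with a lower curvature bound a limit of smooth manifolds of the same dimension that satisfy almost the same bound? Some restriction is necessary, even for spaces that are topological manifolds \cite{Kap02}, and smoothable spaces are studied as a class in their own right \cite{LP24}. If the space is a smooth manifold and only its metric tensor is rough, the problem takes a concrete form. Can a rough metric of positive curvature exist on a manifold that has no smooth one? The question is particularly natural for Lipschitz metrics, $g\in C^{0,1}$. This is the regularity produced by gluing, and it allows the curvature to be a measure concentrated on hypersurfaces. In this work we solve the smoothing problem for Lipschitz metrics on closed manifolds, in every dimension and for both sectional and Ricci curvature.

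Earlier results are of three kinds. First, for $g\in C^1$ convolution loses arbitrarily little of a distributional curvature bound, see \cite{Gra20,KOV24} for Ricci and \cite{EKOV25} for sectional curvature. Second, the gluing theorems of Perelman \cite{Per97} and Kosovski\u{\i} \cite{Kos03}, and their extensions \cite{Sch12,RW23}, smooth those Lipschitz metrics that are singular along one smooth hypersurface only. They work in coordinates adapted to that hypersurface. Third, the Ricci flow smooths rough metrics subject to conditions that it preserves, such as a non-negative curvature operator \cite{Sim05,BCW19} or a lower bound on scalar curvature \cite{JSZ23}. From dimension four on, however, it preserves neither non-negative sectional curvature \cite{BW07,BK23} nor non-negative Ricci curvature \cite{Max11}. To the best of our knowledge the problem has remained open for general Lipschitz metrics.

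We prove that a Lipschitz metric has curvature at least $\kappa$ in the sense of Alexandrov if and only if it has this property distributionally, and that it is then a uniform limit of smooth metrics with $\sec\geq\kappa-o(1)$ (Theorem \ref{thm:sec}). Likewise, a Lipschitz metric with $\Ric\geq Kg$ in distributions is a uniform limit of smooth metrics with Ricci curvature at least $K-o(1)$ (Theorem \ref{thm:ric}). Nothing is assumed about the singular set. In particular, a closed manifold that admits a Lipschitz metric with curvature bounded below by a positive constant admits a smooth metric of positive curvature, in either sense.

The step from $C^1$ to $C^{0,1}$ meets a definite obstacle: convolution now violates the curvature bound by an amount of order one. The idea we use to overcome it is due to Calisti, Graf, Hafemann, Kunzinger and Steinbauer, who introduced it to prove Hawking's singularity theorem for Lipschitz spacetimes \cite{CGHKS25}; see also \cite{BSC26}. They showed that the violation is bounded in $L^\infty$ and tends to zero in $L^p$, and then averaged it out over a family of geodesics. Here we need a pointwise bound in the end, so the averaging has to be done by deforming the metric.

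For sectional curvature we let the error diffuse under the Ricci flow. The difficulty is that the flow creates new errors. Its curvature is of order $t^{-1/2}$, so the reaction term is of the non-integrable order $t^{-1}$. We show that at a plane $\sigma$ of least curvature the reaction term can be substantially negative only if the curvature operator is large on $\sigma$. A Liouville theorem, which rests on the second Bianchi identity, rules this out at small times. For Ricci curvature we instead absorb the error by a conformal change, whose size is controlled by the $L^n$-norm of the error.
\medskip

Our results have two limitations. For $\kappa=0$ the approximating metrics are only almost non-negatively curved. Moreover, the rate $t^{-1/2}$ is critical for our argument, and we do not settle the smoothing problem for merely continuous or H\"older metrics.
\medskip

Section \ref{sec:prelim} fixes the notions of curvature bounds, the regularisation scheme and the facts on the Ricci flow that we need. In Section \ref{sec:est} we estimate the curvature of the regularised metrics. Section \ref{sec:flow} contains the main analytical result, Proposition \ref{prop:flow}. In Section \ref{sec:alex} we pass from triangle comparison to distributional bounds, and Section \ref{sec:main} gives the two smoothing theorems together with an application to gluing.

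\section{Preliminaries}\label{sec:prelim}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq2$, and $g$ is a Lipschitz Riemannian metric on $M$ with length distance $d$. Function space norms refer to a fixed finite atlas. Constants $c_n$ depend only on $n$, and constants may change from line to line unless they are numbered.

\subsection{Lower curvature bounds}

We choose signs so that $R_{1212}$ is the sectional curvature of an orthonormal pair $e_1,e_2$. In coordinates,
\begin{equation}\label{eq:rm}
\Rm[g]=Lg+q(g,\partial g),
\end{equation}
where
\begin{align*}
(Lg)_{ijkl}&=\tfrac12(\partial_j\partial_kg_{il}+\partial_i\partial_lg_{jk}-\partial_i\partial_kg_{jl}-\partial_j\partial_lg_{ik}),\\
q_{ijkl}&=g_{ab}(\Gamma^a_{jk}\Gamma^b_{il}-\Gamma^a_{ik}\Gamma^b_{jl}).
\end{align*}
Similarly $\Ric[g]_{jl}=\partial_i\Gamma^i_{jl}-\partial_j\Gamma^i_{il}+\Gamma^i_{ia}\Gamma^a_{jl}-\Gamma^i_{ja}\Gamma^a_{il}$. Both formulae define distributional tensor fields for $g\in C^{0,1}$. Put $(I_g)_{ijkl}:=g_{ik}g_{jl}-g_{il}g_{jk}$. Let $\Cone$ be the convex cone of algebraic curvature tensors $S$ with $S(X,Y,X,Y)\geq0$ for all $X,Y$. It does not depend on a metric.

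\begin{defi}[Distributional bounds, cf.\ \cite{EKOV25,KOV24}]\label{def:dist}
We write $\sec[g]\geq\kappa$ if the distribution $(\Rm[g]-\kappa I_g)(X,Y,X,Y)$ is non-negative for all smooth vector fields $X,Y$. We write $\Ric[g]\geq Kg$ if $(\Ric[g]-Kg)(X,X)$ is non-negative for all smooth $X$.
\end{defi}

It suffices to check the first condition for constant vector fields in charts. Indeed, the convolutions of $\Rm[g]-\kappa I_g$ with non-negative mollifiers then take values in $\Cone$, and they converge in distributions.

If $(M,d)$ is an \emph{Alexandrov space of curvature $\geq\kappa$}, then all distinct points $x_0,x_1,x_2,x_3$ sufficiently close to each other satisfy
\begin{equation}\label{eq:four}
\theta_{12}+\theta_{23}+\theta_{13}\leq2\pi .
\end{equation}
Here $\theta_{ij}$ is the angle at $x_0$ of the comparison triangle for $x_0,x_i,x_j$ in the model plane of curvature $\kappa$. A closed smooth manifold with $\sec\geq\kappa$ is such a space, and so is any uniform limit of distances of curvature $\geq\kappa_j$ with $\kappa_j\to\kappa$ \cite{BGP92,AKP24}.

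\subsection{Regularisation}\label{ssec:reg}

Fix finitely many charts whose images contain the closed ball $\overline{B_2}\subseteq\R^n$, and a smooth partition of unity $(\xi_\alpha)$ with $\xi_\alpha$ supported in the ball $B_1$ of the $\alpha$-th chart. Let $\rho_\eps$ be a standard non-negative mollifier. For small $\eps$ put
\begin{equation}\label{eq:geps}
g_{\alpha,\eps}:=g*\rho_\eps\quad\text{in the $\alpha$-th chart},\qquad g_\eps:=\sum_\alpha\xi_\alpha\,g_{\alpha,\eps}.
\end{equation}
We call a net of functions or tensor fields \emph{negligible} if it is bounded in $L^\infty$ and tends to zero in $L^1$, hence in every $L^p$ with $p<\infty$. Inside a chart this is understood locally.

The differences $g_{\alpha,\eps}-g$ and $g_\eps-g$ are $O(\eps)$, and their first derivatives are negligible. Moreover,
\begin{equation}\label{eq:second}
\eps\,\partial(f*\rho_\eps)\quad\text{is negligible for every }f\in L^\infty,
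\end{equation}
because $\int\partial\rho_\eps=0$ and translations are continuous in $L^1_{\mathrm{loc}}$.

\subsection{Ricci flow}

Along a smooth Ricci flow $\partial_tg(t)=-2\Ric$ we have $(\partial_t-\Delta)\scal=2|\Ric|^2$. In orthonormal frames evolving by $\partial_te_i=\Ric(e_i)$ the curvature tensor satisfies
\begin{equation}\label{eq:evol}
\partial_tR=\Delta R+Q(R),\qquad Q(R)_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big),
\end{equation}
see \cite[Ch.\ 2]{Bre10}. We use Shi's estimates in the following form \cite{Shi89}, \cite[Sec.\ 7]{Ham95}. If $|\Rm|\leq\Lambda$ on a time interval of length $\tau\leq1/\Lambda$, then $|\nabla^k\Rm|\leq C(n,k)\Lambda\tau^{-k/2}$ at the end of that interval.

The next lemma is essentially due to Simon \cite{Sim05}. We recall how it follows from his existence theorem \cite{Sim02}.

\begin{lem}[Flows from the regularised metrics]\label{lem:simon}
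There are $A,T>0$ and a smooth metric $h$ with the following property. For all small $\eps$ the Ricci flow $\hat g_\eps(t)$ starting at $g_\eps$ exists on $[0,T]$ and satisfies $|\Rm|\leq A/\sqrt t$. Moreover, $\hat g_\eps(t)$ is isometric to a smooth metric $g_\eps(t)$ with
\[
\tfrac12h\leq g_\eps(t)\leq2h,\qquad\|g_\eps(t)\|_{C^{0,1}}\leq A,\qquad\|g_\eps(t)-g_\eps\|_{C^0}\leq A\sqrt t .
\]
\end{lem}

\begin{proof}
Fix a small $\delta=\delta(n)>0$ and a smooth $h$ with $(1+\delta)^{-1}h\leq g_\eps\leq(1+\delta)h$ for all small $\eps$. In this proof $\nabla$ and all norms refer to $h$. By \cite{Sim02} the Ricci--DeTurck flow
\[
\partial_t\gamma=\gamma^{ab}\nabla_a\nabla_b\gamma+\gamma^{-1}*\gamma^{-1}*\nabla\gamma*\nabla\gamma+\gamma^{-1}*\gamma*\Rm[h],\qquad\gamma(0)=g_\eps,
\]
has a smooth solution on $[0,T]$ with $(1+2\delta)^{-1}h\leq\gamma\leq(1+2\delta)h$ and $|\nabla^k\gamma|\leq C_kt^{-k/2}$. Here $T\leq1$ and $C_k$ depend only on $\delta$ and $h$.

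Let $P:=\partial_t-\gamma^{ab}\nabla_a\nabla_b$. The equation and Young's inequality give
\[
P|\gamma-h|^2\leq-|\nabla\gamma|^2+C,\qquad P|\nabla\gamma|^2\leq-|\nabla^2\gamma|^2+c_n|\nabla\gamma|^4+C .
\]
Since $|\gamma-h|\leq c_n\delta$, the function $F:=(\delta+|\gamma-h|^2)|\nabla\gamma|^2$ satisfies
\[
PF\leq-(1-c_n\delta)|\nabla\gamma|^4-\delta|\nabla^2\gamma|^2+c_n\delta|\nabla\gamma|^2|\nabla^2\gamma|+C(1+|\nabla\gamma|^2)\leq-\tfrac12|\nabla\gamma|^4+C
\]
for $\delta$ small. The $g_\eps$ are uniformly Lipschitz, so the maximum principle bounds $|\nabla\gamma|$ independently of $\eps$.

In a chart, $v=\partial\gamma$ now solves a linear system $\partial_tv=\gamma^{ab}\partial_a\partial_bv+b*\partial v+f$ with $b$ and $f$ bounded. Rescale $B_{\sqrt t}(x)\times[t/2,t]$ parabolically to unit size. The leading coefficients become uniformly smooth, so interior $W^{2,p}$-estimates give $|\partial v|\leq C/\sqrt t$. Hence $|\Rm[\gamma]|+|\partial_t\gamma|\leq C/\sqrt t$. Put $g_\eps(t):=\gamma(t)$. Pulling back by the DeTurck diffeomorphisms gives the Ricci flow $\hat g_\eps(t)$.
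\end{proof}

\section{Curvature estimates}\label{sec:est}

This section measures how far the metrics \eqref{eq:geps} are from satisfying the curvature bound of $g$. The result adapts the central estimate of \cite{CGHKS25} to our setting.

\begin{prop}\label{prop:reg}
\leavevmode
\begin{enumerate}
\item If $\sec[g]\geq\kappa$, there is a negligible net of smooth positive functions $u_\eps$ such that $\sec[g_\eps]\geq\kappa-u_\eps$.
\item If $\Ric[g]\geq Kg$, there is such a net with $\Ric[g_\eps]\geq(K-u_\eps)g_\eps$.
\end{enumerate}
\end{prop}

We first work in a single chart. The assertion on the Ricci tensor below is \cite[Prop.\ 3.1]{CGHKS25}. It is stated there for Lorentzian metrics, so we include a short proof.

\begin{lem}[Friedrichs-type lemma]\label{lem:fried}
In each chart, the nets
\[
\Rm[g*\rho_\eps]-\Rm[g]*\rho_\eps\qquad\text{and}\qquad\Ric[g*\rho_\eps]-\Ric[g]*\rho_\eps
\]
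are negligible.
\end{lem}

\begin{proof}
The operator $L$ in \eqref{eq:rm} commutes with convolution. Both $q(g*\rho_\eps,\partial g*\rho_\eps)$ and $q(g,\partial g)*\rho_\eps$ differ from $q(g,\partial g)$ by a negligible net. This proves the first claim, and the terms of $\Ric$ that are quadratic in $\Gamma$ are treated in the same way.

The remaining terms have the form $\partial_j\big(a_\eps(f*\rho_\eps)-(af)*\rho_\eps\big)$. Here $f$ is a component of $\partial g$, while $a$ and $a_\eps$ are corresponding components of $g^{-1}$ and $(g*\rho_\eps)^{-1}$. Since $a_\eps-a$ is $O(\eps)$ and has negligible derivatives, \eqref{eq:second} shows that $\partial_j((a_\eps-a)(f*\rho_\eps))$ is negligible. Next,
\[
\partial_j\big(a(f*\rho_\eps)-(af)*\rho_\eps\big)(x)=\partial_ja(x)\,(f*\rho_\eps)(x)+\int\big(a(x)-a(y)\big)\,\partial_j\rho_\eps(x-y)f(y)\,\dint y .
\]
Both terms are bounded, as $a$ is Lipschitz. Let $x$ be a Lebesgue point of $f$ at which $a$ is differentiable. The first term tends to $\partial_ja(x)f(x)$. The second tends to $f(x)\partial_ia(x)\int z^i\partial_j\rho_1(z)\,\dint z=-\partial_ja(x)f(x)$. Dominated convergence finishes the proof.
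\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
In any chart $\sum_\alpha[L,\xi_\alpha]=0$, and therefore
\[
Lg_\eps-\sum_\alpha\xi_\alpha Lg_{\alpha,\eps}=\sum_\alpha[L,\xi_\alpha](g_{\alpha,\eps}-g).
\]
The commutators are of first order, so the right hand side is negligible. By \eqref{eq:rm}, the net $\Rm[g_\eps]-\sum_\alpha\xi_\alpha\Rm[g_{\alpha,\eps}]$ is negligible. Contract it with $g_\eps^{-1}$. We have $g_\eps^{-1}-g_{\alpha,\eps}^{-1}=O(\eps)$, and $\eps\,\Rm[g_{\alpha,\eps}]$ is negligible by \eqref{eq:second}. Hence $\Ric[g_\eps]-\sum_\alpha\xi_\alpha\Ric[g_{\alpha,\eps}]$ is negligible as well.

In case (i) the tensor $T_{\alpha,\eps}:=(\Rm[g]-\kappa I_g)*\rho_\eps$, formed in the $\alpha$-th chart, takes values in $\Cone$. By the above and Lemma \ref{lem:fried}, the smooth tensors
\[
E_\eps:=\Rm[g_\eps]-\kappa I_{g_\eps}-\sum_\alpha\xi_\alpha T_{\alpha,\eps}
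\]
form a negligible net. So $u_\eps:=(|E_\eps|_{g_\eps}^2+\eps^2)^{1/2}$ has the required properties. In case (ii) argue in the same way with the positive semidefinite tensors $(\Ric[g]-Kg)*\rho_\eps$.
\end{proof}

\section{Sectional curvature along the Ricci flow}\label{sec:flow}

All metrics in this section are smooth. We show that, up to a small loss, a deficit in a sectional curvature bound evolves no worse than a solution of the heat equation.

\begin{prop}[Almost preservation]\label{prop:flow}
Given $n$, $\kappa\in\R$ and $A,B,T,\eta>0$, there is $\tau\in(0,T]$ with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow on a closed $n$-manifold with $|\Rm|\leq A/\sqrt t$. Let $u$ be a smooth solution of $\partial_tu=\Delta_{g(t)}u$ with $0\leq u\leq B$ and $\sec[g(0)]\geq\kappa-u(\cdot,0)$. Then
\[
\sec[g(t)]\geq\kappa-u(\cdot,t)-\eta\qquad\text{for all }t\in[0,\tau].
\]
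\end{prop}

For an algebraic curvature tensor $R$ and a plane $\sigma$ with orthonormal basis $e_1,e_2$, put
\[
|R(\sigma)|^2:=\sum_{p,q}R_{12pq}^2 .
\]
This measures the whole image of $e_1\wedge e_2$ under the curvature operator. Our first lemma shows that it controls the negative part of the reaction term. Its use of the second variation is modelled on the argument of Brendle and Schoen for isotropic curvature \cite{BS09}.

\begin{lem}[The reaction term]\label{lem:alg}
If $\sigma$ minimises the sectional curvature of $R$, then
\[
Q(R)_{1212}\geq-c_n|R|\,|R(\sigma)|.
\]
\end{lem}

\begin{proof}
Let $m:=R_{1212}$ and $S:=R-mI$, so that $S\in\Cone$ and $S_{1212}=0$. Since $Q$ is quadratic and $|m|\leq|R(\sigma)|\leq|R|$, we have $|Q(R)-Q(S)|\leq c_n|R||R(\sigma)|$. It therefore suffices to estimate $Q(S)_{1212}$.

For $v,w\perp\sigma$ the polynomial $s\mapsto S(e_1+sv,e_2+sw,e_1+sv,e_2+sw)$ is non-negative and vanishes at $0$. So its linear coefficient vanishes, which gives
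\begin{equation}\label{eq:first}
S_{121p}=S_{122p}=0\qquad\text{for all }p.
\end{equation}
Define matrices with indices $p,q\geq3$ by
\[
a_{pq}:=S_{1p1q},\qquad b_{pq}:=S_{2p2q},\qquad c_{pq}:=S_{1p2q},\qquad\omega_{pq}:=S_{12pq}=R_{12pq}.
\]
The first Bianchi identity gives $\omega=c-c^\top$. With $f:=c+\omega$, the quadratic coefficient of our polynomial is
\[
w^\top aw+v^\top bv+2S(v,e_2,e_1,w)+2S(e_1,e_2,v,w)=w^\top aw+v^\top bv-2w^\top fv\ \geq\ 0 .
\]
Consequently both matrices
\[
\begin{pmatrix}a&-f\\-f^\top&b\end{pmatrix},\qquad\begin{pmatrix}b&f^\top\\f&a\end{pmatrix}
\]
are positive semidefinite. The trace of their product is non-negative, that is, $\tr(ab)\geq\tr(f^2)$.

The matrices $c$ and $f$ have the same symmetric part, and their antisymmetric parts are $\frac12\omega$ and $\frac32\omega$. Thus $\tr(f^2)=\tr(c^2)-2|\omega|^2$. By \eqref{eq:evol} and \eqref{eq:first},
\[
Q(S)_{1212}=|\omega|^2+2\tr(ab)-2\tr(c^2)\geq-3|\omega|^2\geq-3|R|\,|R(\sigma)|.\qedhere
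\]
\end{proof}

For a single tensor $S\in\Cone$ with $S_{1212}=0$, the matrix $\omega$ need not vanish. The next lemma shows that it does vanish for decaying solutions of the linearised flow.

\begin{lem}[Liouville theorem]\label{lem:liou}
Let $S:\R^n\times(0,\infty)\to\Cone$ be a smooth solution of $\partial_tS=\Delta S$ that satisfies the second Bianchi identity and $|S|\leq A/\sqrt t$. If $S_{1212}(0,1)=0$, then $S_{12pq}\equiv0$ for all $p,q$.
\end{lem}

\begin{proof}
The function $S_{1212}$ is a non-negative solution of the heat equation and is bounded for $t\geq t_0>0$. It is therefore the convolution of $S_{1212}(\cdot,t_0)$ with the heat kernel. Taking $t_0<1$ arbitrary, we conclude that $S_{1212}\equiv0$. Hence \eqref{eq:first} holds everywhere.

The Bianchi identity in the last pair of indices now gives, for $i\in\{1,2\}$,
\[
\partial_iS_{12pq}=-\partial_pS_{12qi}-\partial_qS_{12ip}=0 .
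\]
So $S_{12pq}$ is independent of $x^1$ and $x^2$. In the first pair of indices, the same identity reads
\[
\partial_jS_{12pq}=-\partial_1S_{2jpq}-\partial_2S_{j1pq}.
\]
Average this over $(x^1,x^2)\in[-\ell,\ell]^2$. The left hand side is unchanged, and the right hand side becomes $O(1/\ell)$, as $S(\cdot,t)$ is bounded. Thus $S_{12pq}$ is constant in space. By the heat equation it is constant in time, and it tends to zero as $t\to\infty$.
\end{proof}

\begin{lem}[Planes of bounded curvature]\label{lem:blow}
Given $n$ and $A,B,T,a>0$, there is $\tau\in(0,T]$ with the following property. Let $g(t)$, $t\in[0,T]$, be a Ricci flow on a closed $n$-manifold with $|\Rm|\leq A/\sqrt t$ and $\sec\geq-B$. If $0<t\leq\tau$ and $\sigma$ is a plane with $\sec(\sigma)\leq B$ at time $t$, then $|\Rm(\sigma)|\leq a/\sqrt t$.
\end{lem}

\begin{proof}
Suppose that there are flows $g_i$, times $t_i\to0$ and planes $\sigma_i$ at points $x_i$ for which the claim fails. Put
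\[
\tilde g_i(s):=t_i^{-1}g_i(t_is),\qquad S_i:=t_i^{-1/2}\,\Rm[\tilde g_i],\qquad0<s\leq T/t_i .
\]
With respect to $\tilde g_i$ we have $|S_i|\leq A/\sqrt s$, and all sectional curvatures of $S_i$ are at least $-B\sqrt{t_i}$. At $s=1$ the sectional curvature of $S_i$ on $\sigma_i$ is at most $B\sqrt{t_i}$, and $|S_i(\sigma_i)|>a$. Shi's estimates, applied to $g_i$ on the intervals $[t/2,t]$, give
\[
|\nabla^kS_i|\leq C(n,k)\,A\,s^{-(k+1)/2}
\]
on each compact subinterval of $(0,\infty)$, once $i$ is large. Moreover, $\partial_sS_i=\Delta S_i+\sqrt{t_i}\,S_i*S_i$.

In particular, $\Rm[\tilde g_i]=\sqrt{t_i}\,S_i$ tends to zero with all its derivatives. So the exponential map of $\tilde g_i(1)$ at $x_i$ is an immersion on balls whose radii tend to infinity. Pull everything back by this map, using an orthonormal basis whose first two vectors span $\sigma_i$. The metrics $\tilde g_i(s)$ then converge to the Euclidean metric in $C^\infty_{\mathrm{loc}}(\R^n\times(0,\infty))$. A subsequence of $S_i$ converges in the same topology to a field $S$. This field satisfies all hypotheses of Lemma \ref{lem:liou}, but $\sum_{p,q}S_{12pq}^2(0,1)\geq a^2$, a contradiction.
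\end{proof}

We now combine these lemmas with a barrier made from the scalar curvature. Barriers of this kind were used by Simon in dimension three \cite{Sim09}.

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $m(x,t)$ be the least sectional curvature at $(x,t)$, and put
\[
\psi:=\scal+n(n-1)(|\kappa|+B)+1 .
\]
Then $(\partial_t-\Delta)\psi\geq0$ and $\psi\geq1$ initially, so $\psi\geq1$ throughout. The norm of a tensor in $\Cone$ is bounded by $c_n$ times its scalar curvature. Applied to $\Rm-mI$ this gives $|\Rm|\leq c_n(|\scal|+|m|)$. By Lemma \ref{lem:alg} there is thus $C_1=C_1(n,\kappa,B)>0$ such that a minimising plane $\sigma$ satisfies
\begin{equation}\label{eq:react}
Q(\Rm)_{1212}\geq-C_1\psi\,|\Rm(\sigma)|\qquad\text{wherever }|m|\leq|\kappa|+B+\psi .
\end{equation}
Also, there is $C_2=C_2(n,\kappa,A,B,T)$ with $4C_1\sqrt t\,\psi\leq C_2$ on $[0,T]$.

\textbf{Step 1.} \emph{The barrier.} Let $a>0$ and $t_1\in(0,T]$ satisfy $4C_1a\sqrt{t_1}<1$. Assume that
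\begin{equation}\label{eq:hyp}
|\Rm(\sigma)|\leq a/\sqrt t\qquad\text{for all }t\in(0,t_1]\text{ and all planes with }\sec(\sigma)\leq\kappa .
\end{equation}
We claim that
\begin{equation}\label{eq:concl}
m\geq\kappa-u-C_2a\qquad\text{for }t\in[0,t_1].
\end{equation}

Let $\varphi(t):=\delta+4C_1a\sqrt t$, where $\delta>0$ is so small that $\varphi\leq1$ on $[0,t_1]$. The continuous function $m-\kappa+u+\varphi\psi$ is positive at $t=0$. Suppose that it vanishes for the first time at $(x,t)$, with $0<t\leq t_1$. There $m\leq\kappa$ and $|m|\leq|\kappa|+B+\psi$.

Take an orthonormal basis $e_1,e_2$ of a minimising plane $\sigma$ at $(x,t)$. Extend it by parallel transport along radial geodesics from $x$, and then in time as in \eqref{eq:evol}. The smooth function $R_{1212}-\kappa+u+\varphi\psi$ is non-negative up to time $t$ and vanishes at $(x,t)$. At this point \eqref{eq:evol}, \eqref{eq:react} and \eqref{eq:hyp} give
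\[
0\geq(\partial_t-\Delta)(R_{1212}+u+\varphi\psi)\geq Q(\Rm)_{1212}+\varphi'\psi\geq\frac{-C_1a+2C_1a}{\sqrt t}\,\psi>0 .
\]
This is absurd. So $m>\kappa-u-\varphi\psi$ on $[0,t_1]$, and $\delta\to0$ yields \eqref{eq:concl}.

\textbf{Step 2.} \emph{A uniform lower bound.} Condition \eqref{eq:hyp} holds with $a=A$ and $t_1=T_1:=\min\{T,(8C_1A)^{-2}\}$. Hence $\sec\geq-B_1$ on $[0,T_1]$, where $B_1:=|\kappa|+B+C_2A$.

\textbf{Step 3.} \emph{Conclusion.} Apply Lemma \ref{lem:blow} with the constants $A$, $B_1$, $T_1$ and $a:=\min\{A,\eta/C_2\}$. Since $\kappa\leq B_1$, it provides $\tau\leq T_1$ such that \eqref{eq:hyp} holds for this $a$ and $t_1=\tau$. Now \eqref{eq:concl} is the assertion.
\end{proof}

\section{Triangle comparison for Lipschitz metrics}\label{sec:alex}

To apply Proposition \ref{prop:reg} to Alexandrov spaces, we have to extract a distributional inequality from \eqref{eq:four}.

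\begin{prop}\label{prop:alex}
If $g\in C^{0,1}$ and $(M,d)$ is an Alexandrov space of curvature $\geq\kappa$, then $\sec[g]\geq\kappa$.
\end{prop}

For a smooth metric the curvature appears in the fourth order expansion of $d^2$. For a Lipschitz metric, such an expansion still holds after integration over the base point. We work in a chart, with $x$ ranging over a compact subset $N$ of it, and we write $\partial_yg:=y^i\partial_ig$.

\begin{lem}[Expansion of the distance]\label{lem:dist}
Let $a,b\in\R^n$ and $v:=b-a$, and let $p:N\to\R^n$ be bounded and measurable. Then, as $r\to0$,
\[
d\big(x+ra+r^2p(x),\,x+rb\big)^2=r^2\int_0^1g_{x+r(a+sv)}(v,v)\,\dint s-2r^3g_x(v,p(x))+r^4\big(J(x)+e_r(x)\big),
\]
where $e_r\to0$ in $L^1(N)$. Here $J(x)$ is the minimum of
\begin{equation}\label{eq:J}
\int_0^1\Big((\partial_zg)_x(v,v)+2(\partial_{a+sv}g)_x(v,z')+g_x(z',z')\Big)\,\dint s
\end{equation}
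over all $z\in H^1([0,1],\R^n)$ with $z(0)=p(x)$ and $z(1)=0$. In particular, $J(x)$ is a continuous function of $g_x$, $(\partial g)_x$ and $p(x)$ alone.
\end{lem}

\begin{proof}
The squared distance is the least energy of an $H^1$-curve on $[0,1]$ between the two points, and minimisers stay within distance $Cr$ of $x$. Write such curves as $\gamma=c+r^2z$, where $c(s):=x+r(a+sv)$, $z(0)=p(x)$ and $z(1)=0$. Their energy is
\begin{equation}\label{eq:energy}
r^2\int_0^1g_\gamma(v,v)+2r^3\int_0^1g_\gamma(v,z')+r^4\int_0^1g_\gamma(z',z').
\end{equation}
We have $|g_\gamma-g_c|\leq Cr^2|z|$ and $|g_\gamma-g_x|\leq Cr$. So \eqref{eq:energy} equals
\[
r^2\int_0^1g_c(v,v)-2r^3g_x(v,p(x))+r^4\Big(\int_0^1g_\gamma(z',z')+O\big(1+\|z'\|_{L^2}\big)\Big).
\]
Comparison with affine $z$ shows that for minimisers $z$ is bounded in $H^1$, uniformly in $r$ and $x$. The minimisers of \eqref{eq:J} are bounded as well. It therefore suffices to expand \eqref{eq:energy} uniformly for $z$ in a fixed ball of $H^1$, on which $|z|\leq Z$, say.

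In the last term of \eqref{eq:energy} we use $g_\gamma=g_x+O(r)$. In the middle term we use
\[
g_\gamma=g_x+r(\partial_{a+sv}g)_x+o(r).
\]
This holds uniformly in $s$ and $z$ whenever $g$ is differentiable at $x$, and the remainder is always $O(r)$. For the first term put
\[
\delta_r(x):=\sup_{|y|\leq Z}\big|r^{-2}(g_{x+r^2y}-g_x)-(\partial_yg)_x\big| .
\]
By Rademacher's theorem $\delta_r$ is negligible. For all $s$, and almost all $x$,
\[
\sup_{|y|\leq Z}\big|r^{-2}(g_{c(s)+r^2y}-g_{c(s)})-(\partial_yg)_x\big|\leq\delta_r(c(s))+Z\,\big|(\partial g)_{c(s)}-(\partial g)_x\big| .
\]
Since $c(s)$ is a translate of $x$ by $O(r)$, the right hand side tends to zero in $L^1(N)$, uniformly in $s$. Thus the coefficient of $r^4$ differs from \eqref{eq:J} by an error whose supremum over $z$ tends to zero in $L^1(N)$. Taking the minimum over $z$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alex}]
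Fix linearly independent $a_1,a_2\in\R^n$ and put $a_3:=-a_1-a_2$. With $p(x):=\frac16\sum_i\Gamma_x(a_i,a_i)$, which is bounded, consider the points
\[
x_0:=x+r^2p(x),\qquad x_i:=x+ra_i\quad(i=1,2,3).
\]
Let $d_i:=d(x_0,x_i)$, $d_{ij}:=d(x_i,x_j)$ and
\[
D_r(x):=3\sum_id_i^2-\sum_{i<j}d_{ij}^2 .
\]

\textbf{Step 1.} \emph{A lower bound for $D_r$.} By \eqref{eq:four} there are angles $\theta'_{ij}\in[\theta_{ij},\pi]$ with sum $2\pi$. They are realised by three vectors $w_i\in\R^2$ of lengths $d_i$. Hence
\[
\sum_id_i^2+2\sum_{i<j}d_id_j\cos\theta_{ij}\geq|w_1+w_2+w_3|^2\geq0 .
\]
The law of cosines in the model plane gives
\[
d_{ij}^2=d_i^2+d_j^2-2d_id_j\cos\theta_{ij}-\frac\kappa3\,d_i^2d_j^2\sin^2\theta_{ij}+O(r^6).
\]
Since $g$ is continuous, $r^{-4}d_i^2d_j^2\sin^2\theta_{ij}$ converges uniformly to $I_g(a_i,a_j,a_i,a_j)$. This equals $I_g(a_1,a_2,a_1,a_2)$ for all three pairs. Therefore, uniformly in $x$,
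\begin{equation}\label{eq:Dlow}
r^{-4}D_r\geq\kappa\,I_g(a_1,a_2,a_1,a_2)-o(1).
\end{equation}

\textbf{Step 2.} \emph{The limit of $r^{-4}D_r$.} Apply Lemma \ref{lem:dist} to the six distances, with $p$ replaced by $0$ for the $d_{ij}$. The terms with the factor $r^3$ cancel, because $\sum_ia_i=0$. The terms with the factor $r^2$ add up to $r^2\lambda_r$, where
\[
\lambda_r(x):=3\sum_i\int_0^1g_{x+rsa_i}(a_i,a_i)\,\dint s-\sum_{i<j}\int_0^1g_{x+r(a_i+s(a_j-a_i))}(a_j-a_i,a_j-a_i)\,\dint s .
\]
For a symmetric bilinear form $\beta$ and $\{i,j,k\}=\{1,2,3\}$ we have
\[
\beta(a_j-a_i,a_j-a_i)=2\sum_l\beta(a_l,a_l)-3\beta(a_k,a_k),\qquad\tfrac12(a_i+a_j)=-\tfrac12a_k .
\]
These identities show that $\lambda_r$ vanishes when $g$ is affine. Now $\lambda_r$ is linear in $g$ and commutes with translations. Transferring the translations to a test function and using Taylor's formula, we find $r^{-2}\lambda_r\to L'g$ in distributions, where $L'$ is a homogeneous second order operator with constant coefficients. Altogether,
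\begin{equation}\label{eq:Dlim}
r^{-4}D_r\to L'g+F(g,\partial g)\qquad\text{in distributions}.
\end{equation}
The operator $L'$ and the continuous function $F$ depend only on $a_1$ and $a_2$.

\textbf{Step 3.} \emph{Identification of the limit.} Suppose for a moment that $g$ is any smooth metric. Then
\[
v_i:=\exp_{x_0}^{-1}x_i=ra_i-r^2p+\tfrac12r^2\Gamma(a_i,a_i)+O(r^3),
\]
so $\sum_iv_i=O(r^3)$ by our choice of $p$. The classical expansion
\[
d_{ij}^2=|v_i-v_j|^2-\tfrac13\Rm(v_i,v_j,v_i,v_j)+O(r^5)
\]
yields $D_r=r^4\,\Rm[g](a_1,a_2,a_1,a_2)+O(r^5)$. The $2$-jet of a smooth metric at a point can be prescribed freely. Comparing \eqref{eq:Dlim} with \eqref{eq:rm}, we conclude that $L'$ and $F$ are the evaluations of $L$ and $q$ on $(a_1,a_2,a_1,a_2)$.

So the limit in \eqref{eq:Dlim} is $\Rm[g](a_1,a_2,a_1,a_2)$ for Lipschitz $g$ as well. By \eqref{eq:Dlow} the inequality of Definition \ref{def:dist} holds for constant vector fields, which suffices.
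\end{proof}

\section{Smoothing theorems for Lipschitz metrics}\label{sec:main}

We can now state and prove the main results, first for sectional and then for Ricci curvature.

\subsection{The sectional case}

\begin{thm}[$C^{0,1}$-smoothing theorem, I]\label{thm:sec}
Let $g$ be a Lipschitz Riemannian metric on a closed manifold $M$ and let $\kappa\in\R$. The following are equivalent:
\begin{enumerate}
\item $(M,d)$ is an Alexandrov space of curvature $\geq\kappa$.
\item $\sec[g]\geq\kappa$ in the distributional sense.
\item There are smooth metrics $g_j$ on $M$, bounded in $C^{0,1}$ and converging uniformly to $g$, with $\sec[g_j]\geq\kappa-1/j$.
\end{enumerate}
\end{thm}

\begin{rem}
If $\kappa\neq0$, multiplying $g_j$ by constants that tend to $1$ gives $\sec[g_j]\geq\kappa$. In particular, for $\kappa>0$ each of the three conditions implies that $M$ carries a smooth metric of positive sectional curvature.
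\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:sec}]
The implication (i)$\Rightarrow$(ii) is Proposition \ref{prop:alex}. The implication (iii)$\Rightarrow$(i) is the stability of Alexandrov's condition.

Assume (ii) and let $\eta>0$. Proposition \ref{prop:reg}(i) provides $B$ and smooth functions $u_\eps$ with
\[
0<u_\eps\leq B,\qquad\|u_\eps\|_{L^1}\to0,\qquad\sec[g_\eps]\geq\kappa-u_\eps .
\]
Let $\hat g_\eps(t)$ be the Ricci flows of Lemma \ref{lem:simon}, and let $U_\eps$ solve $\partial_tU_\eps=\Delta_{\hat g_\eps(t)}U_\eps$ with initial value $u_\eps$. Then $0\leq U_\eps\leq B$. By Proposition \ref{prop:flow} we can fix a time $t>0$, independent of $\eps$, such that $A\sqrt t\leq\eta$ and
\begin{equation}\label{eq:almost}
\sec[\hat g_\eps(t)]\geq\kappa-U_\eps(\cdot,t)-\eta .
\end{equation}

It remains to show that $U_\eps(\cdot,t)\to0$ uniformly as $\eps\to0$. The scalar curvature of the flows is at least $-C_0$, where $C_0:=n(n-1)(|\kappa|+B)$. Hence
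\[
\frac{\dint}{\dint s}\int_MU_\eps\,\mathrm{dvol}_{\hat g_\eps(s)}=-\int_M\scal\cdot U_\eps\,\mathrm{dvol}_{\hat g_\eps(s)}\leq C_0\int_MU_\eps\,\mathrm{dvol}_{\hat g_\eps(s)},
\]
and the integral of $U_\eps(\cdot,t)$ tends to zero.

By Bochner's formula, $(\partial_s-\Delta)|\nabla U_\eps|^2=-2|\nabla^2U_\eps|^2$ along a Ricci flow. So $U_\eps^2+2s|\nabla U_\eps|^2$ is a subsolution of the heat equation, and $|\nabla U_\eps|\leq B/\sqrt{2t}$ at time $t$. The metric $\hat g_\eps(t)$ is isometric to $g_\eps(t)$, which lies between $\frac12h$ and $2h$. Thus balls of a given radius have volume bounded below independently of $\eps$. A uniformly Lipschitz family of non-negative functions whose integrals tend to zero then converges to zero uniformly.

For small $\eps$, \eqref{eq:almost} and Lemma \ref{lem:simon} now show that the smooth metric $g_\eps(t)$ satisfies
\[
\sec[g_\eps(t)]\geq\kappa-2\eta,\qquad\|g_\eps(t)-g\|_{C^0}\leq2\eta,\qquad\|g_\eps(t)\|_{C^{0,1}}\leq A .
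\]
As $\eta$ was arbitrary and $A$ does not depend on it, (iii) follows.
\end{proof}

As an application, the smoothing in Kosovski\u{\i}'s gluing theorem extends to interfaces that meet each other. Second fundamental forms are taken with the sign that makes them positive for Euclidean balls.

\begin{cor}[Gluing along a triangulation]\label{cor:glue}
Let $g$ be a continuous Riemannian metric on a closed manifold $M$ with a smooth triangulation. Suppose that $g$ is smooth with $\sec\geq\kappa$ on each closed $n$-simplex. Suppose also that on each $(n-1)$-face the second fundamental forms of the two adjacent simplices satisfy $\mathrm{II}_-+\mathrm{II}_+\geq0$. Then $g$ is a uniform limit of smooth metrics $g_j$ with $\sec[g_j]\geq\kappa-1/j$.
\end{cor}

\begin{proof}
Apply the divergence theorem on each simplex. It shows that $g$ is Lipschitz, and that $\Rm[g]$ is the sum of the classical curvature tensor and a measure carried by the $(n-1)$-faces. Near an interior point of such a face, choose coordinates in which the face is $\{x^n=0\}$. Only the normal derivative of $g$ jumps there. For the jump $[\,\cdot\,]$ in the direction of increasing $x^n$ and tangential indices $a,b$ we have
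\[
(\mathrm{II}_-+\mathrm{II}_+)_{ab}=-\tfrac12\,|\dint x^n|_g\,[\partial_ng_{ab}].
\]
By \eqref{eq:rm}, the singular part of $\Rm[g](X,Y,X,Y)$ is therefore
\[
|\dint x^n|_g^{-1}\,(\mathrm{II}_-+\mathrm{II}_+)(Z,Z)\,\delta(x^n),\qquad Z:=X^nY-Y^nX .
\]
This is non-negative. So $\sec[g]\geq\kappa$, and Theorem \ref{thm:sec} applies.
\end{proof}

\begin{rem}[Comparison with synthetic results]
The implication (ii)$\Rightarrow$(i) of Theorem \ref{thm:sec} was proved in \cite{EKOV25} for $g\in C^1$, together with a weaker statement for Lipschitz metrics. The preprint \cite{OAI26} characterises Alexandrov spaces among $\mathrm{RCD}$ spaces by means of Gigli's distributional curvature tensor. That result is closely related to the equivalence of (i) and (ii), although it is formulated with different test objects, and we have not used it. The main assertion of Theorem \ref{thm:sec} is the existence of the smooth metrics in (iii), which such characterisations do not provide.
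\end{rem}

\subsection{The Ricci case}

For scalar curvature, an error left by regularisation can be removed by a conformal change that solves a linear equation, as in the work of Miao \cite{Mia02}. For the least Ricci eigenvalue the corresponding equation is fully nonlinear, cf.\ \cite{GW07}. We need only an approximate subsolution of it, and convex functions supply one.

\begin{thm}[$C^{0,1}$-smoothing theorem, II]\label{thm:ric}
Let $g$ be a Lipschitz Riemannian metric on a closed manifold $M$ with $\Ric[g]\geq Kg$ in the distributional sense. Then there are smooth metrics $g_j$ on $M$, bounded in $C^{0,1}$ and converging uniformly to $g$, with $\Ric[g_j]\geq(K-1/j)\,g_j$. In particular, if $K>0$, then $M$ carries a smooth metric of positive Ricci curvature.
\end{thm}

\begin{proof}
Let $u_\eps$ be as in Proposition \ref{prop:reg}(ii). In each chart of Section \ref{ssec:reg} consider the Dirichlet problem
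\[
\det D^2w_{\alpha,\eps}=u_\eps^n\quad\text{in }B_2,\qquad w_{\alpha,\eps}=0\quad\text{on }\partial B_2 .
\]
Its right hand side is smooth and positive on $\overline{B_2}$, so it has a smooth convex solution \cite[Thm.\ 1.1]{CNS84}. Alexandrov's estimate \cite[Lem.\ 9.2]{GT01} gives
\[
\sup_{B_2}|w_{\alpha,\eps}|\leq c_n\Big(\int_{B_2}\det D^2w_{\alpha,\eps}\Big)^{1/n}=c_n\|u_\eps\|_{L^n(B_2)}\to0 .
\]
By convexity, $w_{\alpha,\eps}\to0$ in $C^1(\overline{B_1})$. The inequality of arithmetic and geometric means yields a constant $C_3>0$, independent of $\eps$, with $C_3\,g_\eps^{ij}\partial_i\partial_jw_{\alpha,\eps}\geq u_\eps$.

Put $v_\eps:=C_3\sum_\alpha\xi_\alpha w_{\alpha,\eps}$, so that $v_\eps\to0$ in $C^1(M)$. The Christoffel symbols of $g_\eps$ are uniformly bounded. Hence the $g_\eps$-Hessian of $v_\eps$ differs from $C_3\sum_\alpha\xi_\alpha D^2w_{\alpha,\eps}$ by a term that tends to zero uniformly. It follows that, uniformly on $M$,
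\[
\nabla^2v_\eps\geq-o(1)\,g_\eps,\qquad\Delta v_\eps\geq u_\eps-o(1).
\]
The transformation law of the Ricci tensor now gives
\begin{align*}
\Ric[e^{-2v_\eps}g_\eps]&=\Ric[g_\eps]+(n-2)\big(\nabla^2v_\eps+\dint v_\eps\otimes\dint v_\eps\big)+\big(\Delta v_\eps-(n-2)|\dint v_\eps|^2\big)g_\eps\\
&\geq(K-u_\eps)g_\eps+\big(u_\eps-o(1)\big)g_\eps=\big(K-o(1)\big)\,e^{-2v_\eps}g_\eps .
\end{align*}
The metrics $e^{-2v_\eps}g_\eps$ are bounded in $C^{0,1}$ and converge uniformly to $g$, so a suitable sequence of them has the required properties.
\end{proof}

\begin{rem}[Comparison with synthetic Ricci bounds]
Mondino and Ryborz \cite{MR24} proved that distributional and synthetic lower Ricci bounds agree on closed manifolds for metrics in $C^0\cap W^{1,2}$. Combined with their result, Theorem \ref{thm:ric} shows that an $\mathrm{RCD}(K,n)$ space given by a Lipschitz metric and its volume measure on a closed $n$-manifold is a non-collapsed Ricci limit space.
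\end{rem}

\end{document}
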